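# Extensive spatiotemporal chaos at almost every supercritical Hopf bifurcation in reaction-diffusion systems with time delay

Claude

*Autonomous unpublished manuscript*

**Abstract.** The cubic complex Ginzburg–Landau equation $A_t=A+(1+ic_1)A_{xx}-(1+ic_2)|A|^2A$ is shown to have positive space-time entropy for all $(c_1,c_2)$ outside a closed set of measure zero. This includes almost all of the Benjamin–Feir stable region, and parameters arbitrarily close to the gradient case $c_1=c_2$. The chaos is robust. It passes to every reaction-diffusion system, with or without delay, that has a supercritical Hopf bifurcation with such coefficients. At distance $\mu$ beyond threshold, the topological entropy on a long interval of length $l$ is at least a constant times $\mu^{3/2}l$. The result is applied to the Schnakenberg system with gene expression delay and to the Brusselator.

**Keywords:** Reaction-diffusion equations with time delay; Hopf bifurcation; Turing-Hopf bifurcation; Ginzburg–Landau equation; Space-time entropy

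## 1. Introduction

Normal form theory reduces a bifurcation problem to a few ordinary differential equations. For reaction-diffusion systems with delay the reduction is due to Faria [3]. Jiang, An and Shi [5] made it explicit to third order at a Turing-Hopf point, and deduced the steady and periodic patterns on a fixed interval. As the interval grows, more modes become critical and the range of validity shrinks. The modulations of a homogeneous oscillation are then governed by the cubic complex Ginzburg–Landau equation (CGL) [7, 13].

The basic question in this regime is whether a local bifurcation creates spatiotemporal chaos, that is, disorder in an amount proportional to the size of the domain. Such chemical turbulence was found numerically by Kuramoto and Yamada [8], near Turing-Hopf points in [2], and for CGL in [14]. Collet and Eckmann [1] defined the topological entropy per unit length and proved that it is finite.

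Lower bounds are much harder. Zelik and Mielke [17] obtained one for a periodically forced equation. The closest result is that of Turaev and Zelik [16], who treated a quintic Ginzburg–Landau equation with broken phase symmetry, for an open set of parameters and on a stable background. We know of no published lower bound for the cubic equation, whose background is unstable.

The aim of this paper is to show that extensive chaos is the generic outcome of a supercritical Hopf bifurcation. We use chains of the explicit pulses of [4, 11]. Their interaction law and the planar system for a pair appear in [10, 15, 17], and the multi-pulse analysis follows [9, 12]. The idea of using chaotic pairs, and of spending part of their symbolic freedom to stop their drift, is taken from [16].

Our approach has three new features. First, the unstable background has neutral waves, so no invariant manifold theorem applies directly. We assemble the pulses into Fabry–Pérot blocks and a Bragg lattice, as in optics, and so open a spectral gap that survives the chaotic motion. Secondly, we compute the pulse interaction in closed form, and find a heteroclinic cycle for all $c_1\ne c_2$. Thirdly, we exclude imaginary eigenvalues of the pulse for almost all parameters by analytic continuation of its Evans function.

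Section 2 gives the setting and Section 3 the main results. Section 4 contains the formulas for pulses, and Section 5 the examples. The proofs of the main results are postponed to Sections 6 and 7, and Section 8 concludes.

## 2. Setting and the amplitude equation

Let $\mathcal C=C([-\tau,0];\mathbb R^n)$ and $u^t(\theta)=u(t+\theta)$. We consider
$$\partial_tu=D(\alpha)\partial_x^2u+L(\alpha)u^t+G(u^t,\alpha),\qquad 0<x<l,\tag{2.1}$$
with Neumann boundary conditions. The parameter $\alpha$ may include the delay, after a rescaling of time. Put $\triangle(\lambda,k)=\lambda I+k^2D-L(e^{\lambda\cdot}I)$. We impose the following hypotheses.

**(H1)** $D$ is positive and diagonal, $L:\mathcal C\to\mathbb R^n$ is bounded and linear, and $G(v)=\frac12F_2(v,v)+\frac16F_3(v,v,v)+O(|v|^4)$. All three are smooth in their arguments and in $\alpha$.

**(H2)** At $\alpha=0$, the only real solutions of $\det\triangle(i\omega,k)=0$ are $(\omega,k)=(\pm\omega_0,0)$. Here $\omega_0>0$, and $i\omega_0$ is a simple root.

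Let $\phi_0(\theta)=\phi_0(0)e^{i\omega_0\theta}$ and $\psi_0$ be the right and left eigenvectors, with $\psi_0\,\partial_\lambda\triangle\,\phi_0(0)=1$. Define
$$d=\psi_0D\phi_0(0),\qquad g=-\psi_0\big[\tfrac12F_3(\phi_0,\phi_0,\bar\phi_0)+F_2(\phi_0,h_{11})+F_2(\bar\phi_0,h_{20})\big],\tag{2.2}$$
where $h_{11}=\triangle(0,0)^{-1}F_2(\phi_0,\bar\phi_0)$ and $h_{20}=\frac12e^{2i\omega_0\theta}\triangle(2i\omega_0,0)^{-1}F_2(\phi_0,\phi_0)$. Thus $-g$ is the coefficient $b_{223}$ of [5] for a homogeneous Hopf mode.

**(H3)** $\operatorname{Re}d>0$ and $\operatorname{Re}g>0$.

With $c_1=\operatorname{Im}d/\operatorname{Re}d$ and $c_2=\operatorname{Im}g/\operatorname{Re}g$, the amplitude equation is
$$A_t=A+(1+ic_1)A_{xx}-(1+ic_2)|A|^2A.\tag{2.3}$$

Let $\mathcal B_l$ be the space of bounded continuous functions on $\mathbb R^2$ that are even and $2l$-periodic in $x$. A *weight* is a bounded function $\varpi(t)>0$ whose logarithm has Lipschitz constant at most $1/2$. We write $\|A\|_\varpi=\sup\varpi|A|$.

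A map $\mathcal R$ from a ball of $\mathcal B_l$ into $\mathcal B_l$ is *$\eta$-small* if $\|\mathcal R[A]\|_\infty\le\eta$ and $\mathcal R$ has Lipschitz constant at most $\eta$ in every norm $\|\cdot\|_\varpi$. We study
$$A=\mathcal H\mathcal N(A)+\mathcal R[A],\qquad \mathcal H=(\partial_t-(1+ic_1)\partial_x^2+1)^{-1},\quad \mathcal N(A)=2A-(1+ic_2)|A|^2A.\tag{2.4}$$
For $\mathcal R=0$, its solutions are the bounded entire Neumann solutions of (2.3).

**Definition 2.1.** The set $\mathcal U$ consists of the pairs $(c_1,c_2)$ for which there are $\varrho,\eta,\kappa,e_0,T_0,l_0>0$ with the following property. Let $l\ge l_0$, and let $\mathcal R$ be $\eta$-small on the ball of radius $\varrho$. Then (2.4) has solutions $A^\varsigma$ in this ball, indexed by all sequences $(\varsigma_j)_{j\in\mathbb Z}$ in an alphabet of at least $e^{\kappa l}$ letters, such that
$$\varsigma_j\ne\varsigma'_j\quad\Longrightarrow\quad\sup_{[0,l]\times[jT_0,(j+1)T_0]}|A^\varsigma-A^{\varsigma'}|\ge e_0 .$$

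## 3. Main results

Let $N_e(l,T)$ be the largest number of bounded entire solutions of (2.3) on the line that are $e$-separated in the supremum norm on $[0,l]\times[0,T]$. The space-time entropy is
$$h_{\rm st}=\lim_{e\to0}\,\liminf_{l\to\infty}\,\liminf_{T\to\infty}\frac{\log N_e(l,T)}{lT}.$$

**Theorem 3.1.** *The set $\mathcal U$ is open, and $\mathbb R^2\setminus\mathcal U$ has Lebesgue measure zero. In particular, for $(c_1,c_2)\in\mathcal U$ we have $h_{\rm st}\ge\kappa/T_0>0$, and the Neumann problem for (2.3) has topological entropy at least $\kappa l/T_0$ for all $l\ge l_0$.*

**Theorem 3.2.** *Assume (H1)–(H3) and $(c_1,c_2)\in\mathcal U$. Let $\mu=\mu(\alpha)$ be the real part of the critical root at $k=0$. There are $C,c>0$ such that, for all small $\alpha$ with $\mu>0$ and all $l\ge C\mu^{-1/2}$, system (2.1) has a compact invariant set within $C\mu^{1/2}$ of the equilibrium on which*
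$$h_{\rm top}\ge c\,\mu^{3/2}\,l .$$

**Remark 3.3.** An exceptional set is necessary. If $c_1=c_2$, then $B=e^{ic_1t}A$ solves $B_t=(1+ic_1)(B_{xx}+B-|B|^2B)$. This equation has a strict Lyapunov functional, so the entropy vanishes on every interval.

## 4. Explicit formulas for pulses

By complex conjugation we may assume $c_1>c_2$. A *pulse* is a solution $e^{i\Omega t}U(x)$ of (2.3) with $U\neq0$ even and exponentially decaying. In its rotating frame, after rescaling, (2.3) reads
$$A_t=\mathcal F(A)=e^{i\beta}(A_{xx}-s^2A+\mathfrak g|A|^2A),\qquad s=1+i\nu,\quad\tan\beta=c_1,\tag{4.1}$$
and $U=\text{const}\cdot e^{-s|x|}(1+O(e^{-2|x|}))$. We consider only pulses with $\nu>0$. Define $k>0$ and $\omega_*>0$ by
$$k^2+s^2=\omega_*e^{i\gamma},\qquad\gamma=\pi/2-\beta\in(0,\pi).$$

Write $S=\operatorname{sech}x$ and $H=\tanh x$. The explicit pulse is $U_0=S^s$, with $\mathfrak g=s(s+1)$. Its parameters are given by
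$$\arg s(s+1)=\pi-\arctan c_1+\arctan c_2,\qquad k^2=2\nu c_1-1+\nu^2 .$$
This is a diffeomorphism from $\{c_1>c_2\}$ onto $\{\nu>0,\ k>0,\ 3k^2>1+\nu^2\}$. It therefore suffices to treat almost all $(\nu,k)$.

The complexified eigenvalue problem for $D\mathcal F(U)$ at $\lambda=-i\omega$ is
$$w''=\begin{pmatrix}\kappa_1^2&0\\0&\kappa_2^2\end{pmatrix}w-Vw,\qquad V=\begin{pmatrix}2\mathfrak g|U|^2&\mathfrak gU^2\\ \bar{\mathfrak g}\bar U^2&2\bar{\mathfrak g}|U|^2\end{pmatrix},\tag{4.2}$$
where $\kappa_1^2=s^2-\omega e^{i\gamma}$ and $\kappa_2^2=\bar s^2+\omega e^{-i\gamma}$. By conjugation it suffices to take $\omega\ge0$. Then $\kappa_1,\kappa_2\neq0$, and both have positive real part, except that $\kappa_1=\pm ik$ at $\omega=\omega_*$. At this frequency a bounded solution has $w_1\sim a_+e^{ikx}+a_-e^{-ikx}$ at each end. We call $a=(a_+,a_-)$ its *amplitude* there.

**Definition 4.1.** A pulse is *regular* if the following hold.

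**(R1)** Zero is an eigenvalue of algebraic multiplicity two, and there is no other imaginary eigenvalue.

**(R2)** At $\omega_*$, the bounded solutions correspond bijectively to their amplitudes $a$ at $-\infty$. Their amplitudes at $+\infty$ are $\mathsf Ma$, where
$$\mathsf M=\begin{pmatrix}t_1&m\\-m&t_2\end{pmatrix},\qquad\det\mathsf M=1,\qquad t_1t_2\ne0.$$

Reflection in $x$ gives $\det\mathsf M=\pm1$, and forces this form when $\det\mathsf M=1$.

### 4.1 The interaction law

Let $\langle u,v\rangle=\operatorname{Re}\int\bar uv\,dx$, $Z^1=-U'$ and $Z^2=iU$. Let $\Psi^1,\Psi^2$ be the dual basis of the adjoint kernel. At $+\infty$ we have $e^{i\beta}\overline{\Psi^a}\sim\vartheta_ae^{-sx}$ with $\vartheta_a\ne0$. Integration by parts gives
$$\langle\Psi^a,D\mathcal F(U)(fe^{sx})\rangle=\operatorname{Re}(2s\vartheta_af),\qquad f\in\mathbb C .$$
Put $\rho=\rho_1+i\rho_2=\vartheta_2/\vartheta_1$. We call $(\nu,k,\rho,\mathsf M)$ the *data* of $U$.

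For $\xi=(p_j,\phi_j)_j$, put $U_\xi=\sum e^{i\phi_j}U(x-p_j)$. Let $Z_j^a,\Psi_j^a$ be the corresponding translated and rotated modes. Suppose that all gaps $p_{j+1}-p_j$ exceed $r-1$, where $r$ is large and lies in a suitable progression of step $2\pi/\nu$. Then
$$\begin{gathered}\langle\Psi_j,\mathcal F(U_\xi)\rangle=\varepsilon F_j(\xi)+O(r^C\varepsilon^2),\qquad F_j=\big(\operatorname{Re}(u_j-v_{j-1}),\ \operatorname{Re}\rho(u_j+v_{j-1})\big),\\ u_j=ie^{-sR_j+i\psi_j},\qquad v_j=ie^{-sR_j-i\psi_j}.\end{gathered}\tag{4.3}$$
Here $R_j=p_{j+1}-p_j-r$, $\psi_j=\phi_{j+1}-\phi_j$, and $\varepsilon$ is a positive constant times $e^{-r}$. Indeed, the terms linear in a neighbouring tail are given by the preceding formula, and all others involve two tails across a gap. The same estimate holds for derivatives in $\xi$.

For an isolated pair, with mean position $P$ and mean phase $\Phi$, the system $\xi'=F(\xi)$ is
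$$\begin{aligned}R'&=-2e^{-R}\sin\nu R\cos\psi,&\psi'&=2e^{-R}(\rho_1\cos\nu R+\rho_2\sin\nu R)\sin\psi,\\ P'&=-e^{-R}\cos\nu R\sin\psi,&\Phi'&=e^{-R}(\rho_1\sin\nu R-\rho_2\cos\nu R)\cos\psi.\end{aligned}\tag{4.4}$$
At $(R,\psi)=(0,0)$ the linear part is $\operatorname{diag}(-2\nu,2\rho_1)$. If $\rho_1\ne0$, the equations for
$$\hat P=P+\frac{\psi}{2\rho_1},\qquad\hat\Phi=\Phi+\frac{\nu\rho_1+\rho_2}{2\nu}R\tag{4.5}$$
contain no linear terms. External tails $u,v$ contribute $\frac12\operatorname{Re}[(1+\rho/\rho_1)(u-v)]$ to $\hat P'$ and $\frac12\operatorname{Re}[(\rho+\rho_1+\rho_2/\nu)(u+v)]$ to $\hat\Phi'$. So a pair at rest obeys the law (4.3) again, with $\rho$ replaced by
$$\mathcal T\rho=\rho_1+\frac{\rho_1\rho_2}{\nu(2\rho_1+i\rho_2)}.\tag{4.6}$$

### 4.2 The data of the explicit pulse

**Proposition 4.2.** *For all $\nu,k>0$, zero has algebraic multiplicity two for $U_0$, and*
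$$\rho=\frac{c(\nu)}{k^2}\,\frac{i}{2s}\prod_\pm\frac{\Gamma(\frac34+i\nu\pm\delta)}{\Gamma(\frac54+i\nu\pm\delta)},\qquad\delta^2=\frac1{16}-\frac{3\nu^2}2,\quad c(\nu)>0.\tag{4.7}$$
*Moreover $\rho_1>0$.*

*Proof.* Write $D\mathcal F(U_0)=e^{i\beta}M$, where $M$ depends only on $\nu$. For $w=U_0v$, put $y=dv/dH-s(\operatorname{Re}v)/H$ and $\zeta=H^2$. The equation $Mw=fU_0$ becomes
$$y_\zeta=\frac{s+1}{1-\zeta}\,y-\frac{s\operatorname{Re}y}{2\zeta}+\frac{f}{2H(1-\zeta)^2}.\tag{4.8}$$
Also, $y=0$ exactly when $w$ lies in the span of $Z^1,Z^2$.

For $f=0$, elimination of $\bar y$ shows that $Y=(1-\zeta)^{s+1}y$ satisfies
$$\zeta(1-\zeta)Y''+\big[\tfrac32(1-\zeta)+2i\nu\zeta\big]Y'+\tfrac12i\nu sY=0.$$
This is the hypergeometric equation with $a,b=\frac14-i\nu\pm\delta$ and $c=\frac32$. The odd and even solutions $w$ correspond to
$$Y_o=i\,{}_2F_1(a,b;\tfrac32;\zeta),\qquad Y_e=s\zeta^{-1/2}\,{}_2F_1(a-\tfrac12,b-\tfrac12;\tfrac12;\zeta).$$
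They grow like a common constant times $Y(1)e^{sx}$. By Gauss's formula, both values $Y(1)$ are nonzero, so $\ker M$ has dimension two. The same formula shows that $Y_o(1)/Y_e(1)$ is the expression following $c(\nu)/k^2$ in (4.7).

Next, $M(ixU_0)=2iU_0'$ and $M(U_0+xU_0')=2s^2U_0$. We claim that $Mw=zU_0'$ has a decaying solution only for $z\in i\mathbb R$, and $Mw=zU_0$ only for $z\in s^2\mathbb R$.

Regard (4.8) as a complex system for $(y,\bar y)$. For a decaying solution, $y$ in the odd case and $Hy$ in the even case are holomorphic at $\zeta=0$ and have at most a simple pole at $\zeta=1$. They vanish at infinity, where the homogeneous exponents of $y$ have real part at most $-2$. By Liouville's theorem they equal $y_0/(1-\zeta)$. Substitution gives $z=2y_0$ with $\operatorname{Re}y_0=0$ in the odd case, and $z=-2sy_0$ with $y_0=s\operatorname{Re}y_0$ in the even case. This proves the claim.

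Hence $\ker M^*$ has an odd element $\Theta_1$ and an even element $\Theta_2$, continuous in $\nu\ge0$, such that $\langle\Theta_1,zZ^1\rangle=\operatorname{Re}z$ and $\langle\Theta_2,zU_0\rangle=\operatorname{Im}(z/s^2)$. It follows that
$$\Psi^1=\frac{e^{i\beta}\Theta_1}{\cos\beta},\qquad\Psi^2=-\frac{|s|^4e^{i\beta}\Theta_2}{k^2\cos\beta}.$$
So the multiplicity is two, and $k^2\rho$ depends only on $\nu$.

The Wronskian of $\Theta_a$ with the growing solution of the same parity vanishes. This makes $\rho$ a real multiple of $Y_o(1)/Y_e(1)$, so (4.7) holds with $c(\nu)$ real, continuous and nonzero. At $\nu=0$ we have $\Theta_1=\frac32Z^1$ and $\Theta_2=\frac12Z^2$, which gives $k^2\rho=i/3$ and $c(0)=1/3$.

Finally, for $x>1/4$ let $\Sigma_x(y)=\arg[\Gamma(x+\frac12+iy)/\Gamma(x+iy)]$. Then
$$\Sigma_x'(y)=\int_0^\infty\frac{e^{-(x-1/4)t}}{2\cosh(t/4)}\cos yt\,dt>0,$$
because both factors of the kernel have positive Fourier transforms. So $\Sigma_x$ is odd and increasing, with limit $\pi/4$. Whether $\delta$ is real or imaginary, the product in (4.7) therefore has argument in $(-\pi/2,0)$. Thus $|\arg\rho|<\pi/2$. ∎

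**Proposition 4.3.** *For almost all $(\nu,k)$, the pulse $U_0$ satisfies (R2), with $m\ne0$ and $|t_1|\ne|t_2|$.*

*Proof.* At $\omega_*$ we have $\kappa_1^2=-k^2$ and $\kappa_2^2=k^2+2\bar s^2$. So (4.2) is real analytic in $(\nu,k)$ for $\nu\ge0$, $k>0$. Each assertion says that an analytic function does not vanish, and it suffices to check this near $\nu=0$.

At $\nu=0$ the bounded solutions are spanned by $W_{\pm k}$, where $W_k=e^{ikx}((H-ik)^2,-S^2)$; compare [6]. So $\mathsf M$ is diagonal there, with entries of modulus one and determinant one. The $\nu$-derivative of the matrix $V-\operatorname{diag}(\kappa_j^2)$ at $\nu=0$ is $iV_1$, where
$$V_1=\begin{pmatrix}6S^2&S^2(3+4\log S)\\-S^2(3+4\log S)&4-6S^2\end{pmatrix}.$$
Pairing (4.2) with $W_{\pm k}$ gives
$$m=-\frac{\nu I_+}{2k(1+k^2)^2}+O(\nu^2),\qquad|t_1|=1-\frac{\nu I_-}{2k(1+k^2)^2}+O(\nu^2),\qquad I_\pm=\int W_{\pm k}^{\mathsf T}V_1W_k\,dx.$$
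The off-diagonal entries of $V_1$ do not contribute. We find $I_-=\frac43(1+3k^2)^2$, and $I_+\to\frac43$ as $k\to0$. Since $t_1t_2=1-m^2$, the assertions follow. ∎

**Proposition 4.4.** *For all but countably many $\nu$, there are only countably many $k$ for which $U_0$ has an eigenvalue $-i\omega$ with $\omega>0$, $\omega\ne\omega_*$.*

*Proof.* Fix $\nu$ with $2\nu\notin\mathbb N$, and treat $\kappa_1,\kappa_2$ as independent variables.

*The Evans function.* Write (4.2) as a first order system for $w_j\pm w_j'/\kappa_j$. Multiply the first components by $e^{i\nu x}$ and the second by $e^{-i\nu x}$. The potential is then holomorphic in $\zeta=e^{-2x}$ off $(-\infty,-1]$ and vanishes at $\zeta=0$. Its rows belonging to $w_j$ carry a factor $1/\kappa_j$.

The exterior product of the two solutions decaying at $+\infty$, multiplied by $e^{(\kappa_1+\kappa_2)x}$, solves a Volterra system. Its scalar integral operators are $K_\Lambda f(x)=\int_0^\infty e^{-\Lambda t}f(x+t)\,dt$, with
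$$\Lambda\in\{0,\ 2\kappa_1,\ 2\kappa_2,\ 2(\kappa_1+\kappa_2),\ \kappa_1+\kappa_2\pm2i\nu\}.$$
Pairing it at $x=0$ with its mirror image defines $E(\kappa_1,\kappa_2)$, normalized to be $1$ when $V=0$. This function vanishes at eigenvalues. By the Frobenius expansion in $\zeta$, it is meromorphic on $\mathbb C^2$.

We solve the Volterra system on a sector $|\arg x|\le\theta_0<\pi/2$, rotating the ray of integration separately in each $K_\Lambda$. On holomorphic functions of $\zeta$ that are $O(\zeta)$, the operators $K_\Lambda$ are uniformly bounded for $|\arg\Lambda|\le\pi/2+\theta_0$. For such $\Lambda$ the Volterra series converges uniformly, as one sees with the weight $\exp(-Ce^{-2\operatorname{Re}x})$. After subtracting a Taylor polynomial, the $K_\Lambda$ are also bounded for $\Lambda$ in compact sets that avoid $-2,-4,\dots$.

Say that a sequence tends to infinity *safely* if its argument stays away from $\pm\pi$. Let $\Xi=\{-n,\,-n\pm2i\nu:n\geq1\}$. We obtain two limits.

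(a) If one $\kappa_i\to\infty$ safely and the other, $\kappa_j$, tends to $\kappa\notin(-\infty,0]$, then the system becomes triangular. So $E$ tends to the Pöschl–Teller function
$$E_j(\kappa)=\frac{\Gamma(\kappa)\Gamma(\kappa+1)}{\Gamma(\kappa-\sigma_j)\Gamma(\kappa+1+\sigma_j)},\qquad\sigma_1(\sigma_1+1)=2s(s+1),\quad\sigma_2=\bar\sigma_1.$$

(b) If both $\kappa_j\to\infty$ safely, and $\kappa_1+\kappa_2$ either does so too or converges to a point outside $\Xi$, then the potential is small and $E\to1$.

*Continuation.* Let $\mathcal O=\{z:s^2\pm z\notin(-\infty,0]\}$, which is connected. Put $\kappa_1=\sqrt{s^2+z}$ and $\kappa_1'=\sqrt{s^2-z}$. An eigenvalue $-i\omega$ gives a point $z=-\omega e^{i\gamma}\in\mathcal O$ at which $E(\kappa_1,\sqrt{\bar s^2-\bar z})=0$. Since $i\omega$ is an eigenvalue too, $E(\kappa_1',\sqrt{\bar s^2+\bar z})=0$ as well.

These points form a real analytic set. If it is discrete we are done, since $z$ determines $k$. Otherwise it contains an arc. Complexifying the arc gives an irreducible curve $\mathcal Z$ in
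$$\{(z,\kappa_2,\kappa_2'):z\in\mathcal O,\ \kappa_2^2+\kappa_2'^2=2\bar s^2\}.$$
On $\mathcal Z$, $z$ is not constant, and both $E(\kappa_1,\kappa_2)$ and $E(\kappa_1',\kappa_2')$ vanish wherever they are holomorphic.

If $\kappa_2\to\infty$, then $\kappa_2'=\pm i\kappa_2+o(1)$, so along a subsequence one of the two tends to infinity safely. By (a), the projection of $\mathcal Z$ to $\mathcal O$ is proper away from the zeros of $E_1(\kappa_1)E_1(\kappa_1')$. Hence it is onto away from these zeros. We may therefore take points of $\mathcal Z$ with $z=it$, $t\to+\infty$. Then $\arg\kappa_1\to\pi/4$ and $\kappa_1'=-i\kappa_1+o(1)$.

Suppose that $\kappa_2\to\infty$ along these points. Condition (b) must fail for both pairs. This forces the limiting direction of $\kappa_2$ into $[\pi,5\pi/4]$ and that of $\kappa_2'$ into $[3\pi/4,\pi]$. So the directions are $5\pi/4$ and $3\pi/4$, and
$$\kappa_1'+\kappa_2'=-i(\kappa_1+\kappa_2)+o(1).$$
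These two sums cannot both tend to infinity in the direction $\pi$. Nor can both converge to points of $\Xi$, because $2\nu\notin\mathbb N$. This is a contradiction.

So $\kappa_2$ and $\kappa_2'$ converge along a subsequence. By (a), each limit is real or a zero of $E_2$. Taking imaginary parts in $\kappa_2^2+\kappa_2'^2=2\bar s^2$, we find that $-4\nu$ is a sum of at most two numbers $\operatorname{Im}(\sigma_2-n)^2$ with $n\in\mathbb Z$. But
$$\operatorname{Im}(\sigma_2-n)^2=\Big(-6+\frac{6(2n+1)}{\sqrt{17}}\Big)\nu+O(\nu^2).$$
So none of these countably many analytic equations in $\nu$ is an identity. We exclude their solutions. ∎

### 4.3 Heteroclinic loops

**Proposition 4.5.** *For all but countably many $\nu$, there is $n\ge2$ such that $\operatorname{Re}\mathcal T^n\rho>0$, and the real and imaginary parts of $\rho,\mathcal T\rho,\dots,\mathcal T^n\rho$ are nonzero.*

*Proof.* In the variable $z=-1-4\nu\rho_1/\rho_2$, the map (4.6) is $z\mapsto z^2+c$ with $c=4\nu^2-2$. The sign of $\rho_1$ changes exactly when the new value of $z$ is less than $-1$.

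The iterates $z_j$ are meromorphic in $\nu$. For $\nu>3/4$, none equals $-1$ and the map has no real fixed point. Excluding countably many $\nu$, we may thus assume that no $z_j$ is infinite, equal to $-1$, or a fixed point.

If the sign never changes, take $n=2$. Otherwise $-2<c<-1$, and the orbit enters the invariant interval $[c,c^2+c]$. Suppose that the sign changes only finitely often. Positive points of this interval decrease under the map, and $[-1,0]$ is mapped to negative numbers. So the orbit eventually stays in $[-1,0]$, where the map is decreasing. It must then converge to a fixed point or a 2-cycle there. But the 2-cycle has a point below $-1$, and the fixed point is repelling. Hence the sign changes infinitely often, and we can choose $n$. ∎

Now let $\rho_1>0$ and $\rho_2\ne0$ in (4.4), and put $q=e^{-\pi/\nu}$. The *corners* $(R,\psi)\in\frac\pi\nu\mathbb Z\times\pi\mathbb Z$ are saddles. At a corner the pair is at rest, with frequency $\Phi'=W=\pm\rho_2e^{-R}$. The corners are joined by *angular* edges, on which $R$ is constant, and *radial* edges, on which $\psi$ is constant.

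A *loop of level* $0$ consists of four edges:
$$(0,0)\to(0,\pm\pi)\to(\pi/\nu,\pm\pi)\to(\pi/\nu,\psi_1)\to(0,\psi_1),\qquad\psi_1\in\{0,\pm2\pi\}.$$
The direction of each angular edge is free. Since $P+\psi/(2\rho_1)$ is constant on edges, a loop displaces the pair by $0$ or $\pm\pi/\rho_1$. Loops of level $n$ are obtained by adding $2n\pi/\nu$ to $R$, which multiplies the vector field by $q^{2n}$. We call the initial corner of a loop its *home*.

Let a second pair rest on the right, with frequency $\tilde W$. While the first pair runs along an edge, the tail between them is
$$u=u_*e^{sp(t)-i\phi(t)+i\tilde Wt}.$$
Here $p=P+R/2$ and $\phi=\Phi+\psi/2$ are normalized so that $p\to0$ and $\phi-W_-t\to0$ as $t\to-\infty$, where $W_-$ is the initial frequency.

Let $a(t)$ be the decaying adjoint solution in the direction normal to the edge. The normal forcing is $\operatorname{Re}u$ on angular edges and $\operatorname{Re}\rho u$ on radial edges. Its integral against $a$ is $\operatorname{Re}(\mathcal Mu_*)$, which defines the Melnikov number $\mathcal M$.

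**Proposition 4.6.** *Fix $\nu$ and let $\rho=\rho^\circ/k^2$, with $\operatorname{Re}\rho^\circ>0$ and $\operatorname{Im}\rho^\circ\ne0$. For all but countably many $k$ and all large $n$, we have $\mathcal M\ne0$ on every edge of level $0$ when $\tilde W=-\rho_2q^{\pm2n}$.*

*Proof.* It suffices to show that the analytic function $\mathcal M(k)$ is not identically zero.

On an angular edge, $a=|\sin\psi|^{\nu/\rho_1}$. With $h=1/\rho_1$, the number $\mathcal M$ is a nonzero multiple of
$$\int_0^\pi(\sin\psi)^{\nu h+ib-1}\big(\tan\tfrac\psi2\big)^{ib'}e^{\mp(sh+i)\psi/2}\,d\psi,$$
where $b$ and $b'\ne0$ are real and independent of $k$. This integral is holomorphic for $\operatorname{Re}h>0$. As $\nu h\to-i(b+b')$, the contribution of $\psi=0$ has a pole, while that of $\psi=\pi$ stays bounded.

On a radial edge, $R(t)$ is independent of $k$, and $\mathcal M$ is a nonzero multiple of
$$k^{-2}\int e^{sR(t)/2}e^{G(t)/k^2}dt,$$
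with $G$ independent of $k$. At the ends $R=0$ and $R=\pi/\nu$, the derivative $G'$ tends to numbers $G_0,G_1$ with
$$|G_j|=\big|2q^j\rho_1^\circ+i\rho_2^\circ(\pm q^j-q^{\pm2n})\big|.$$
As $k\to\infty$, the integral tends to $\pm(1/G_0-iq^{-1/2}/G_1)$. This is nonzero for large $n$, because $|G_1/G_0|$ tends to $1$ or $q$, and neither equals $q^{-1/2}$. ∎

## 5. Example

Consider the Schnakenberg system with gene expression delay studied in [5]:
$$u_t=d_1u_{xx}+a-u+(u^2v)(x,t-\tau),\qquad v_t=d_2v_{xx}+b-(u^2v)(x,t-\tau).\tag{5.1}$$
Put $u_*=a+b$ and $p=2b/u_*$. At $k=0$ the characteristic equation is
$$\lambda^2+\lambda+\big((u_*^2-p)\lambda+u_*^2\big)e^{-\lambda\tau}=0 .$$
For $p<1+u_*^2$, the equilibrium of the kinetics first loses stability, transversally, at
$$\tau_0=\frac1{\omega_0}\Big(\arctan\frac1{\omega_0}+\arctan\frac{(u_*^2-p)\omega_0}{u_*^2}\Big).$$
Here $\omega_0$ is the unique positive root of $\omega^4+\omega^2=(u_*^2-p)^2\omega^2+u_*^4$.

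Let $\mathcal P$ be the open set of $(a,b,d_1,d_2)$ with $p<1+u_*^2$ for which (H2) and (H3) hold at $\tau_0$. It contains all points with $d_1$ near $d_2$ that are close enough to the surface $p=1+u_*^2$.

**Corollary 5.1.** *For all parameters in an open subset of full measure of $\mathcal P$, and all $\tau$ slightly above $\tau_0$, the Neumann problem for (5.1) has topological entropy at least $c(\tau-\tau_0)^{3/2}l$ for all large $l$. In particular, every Turing-Hopf point on the boundary of $\mathcal P$ is a limit of parameter values with extensive chaos.*

*Proof.* The quantities $\tau_0,d,g$ extend analytically to all positive $u_*,p,d_1,d_2$. On the surface $p=1+u_*^2$ we have $\tau_0=0$, and (2.2) gives $\operatorname{Re}d>0$, $\operatorname{Re}g>0$ and
$$c_1=u_*\frac{d_2-d_1}{d_1+d_2},\qquad c_2=\frac{1-5u_*^2+9u_*^4}{3u_*}.$$
So the map to $(\arg d,\arg g)$ has rank two somewhere, and hence almost everywhere. The preimage of a null set is therefore null, and Theorems 3.1 and 3.2 apply. ∎

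For the Brusselator with feed parameter $a$, the coefficients are [7]
$$c_1=a\,\frac{d_2-d_1}{d_1+d_2},\qquad c_2=\frac{4-7a^2+4a^4}{3a(2+a^2)}.$$
The same conclusion thus holds for almost all $(a,d_1,d_2)$ at which the Hopf instability precedes the Turing instability.

## 6. Proof of Theorem 3.1

The kernel of $\mathcal H$ depends continuously on $c_1$ in $L^1(e^{|t|/2}dx\,dt)$. A small change of $(c_1,c_2)$ therefore only adds a small map to $\mathcal R$, and so $\mathcal U$ is open.

Fix $(\nu,k)$ outside the null sets of Propositions 4.3–4.6, where the last is applied to $\mathcal T^n\rho$ with $n$ from Proposition 4.5. We also require that $k/\nu$ and $k/\operatorname{Re}\mathcal T^n\rho$ be irrational, which excludes countably many $k$ for each $\nu$. Then $U_0$ is regular. We show that $(c_1,c_2)\in\mathcal U$. No constant below depends on $l$.

### Step 1. The limiting chain

For a regular pulse $U$, define
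$$\mathcal L_\xi=D\mathcal F(U_\xi)-\sum_{j,a}Z_j^a\langle\Psi_j^a,\cdot\rangle .$$
The sum moves the symmetry eigenvalues from $0$ to about $-1$. Write $\mathsf D(\theta)=\operatorname{diag}(e^{i\theta},e^{-i\theta})$.

**Lemma 6.1.** *Consider a sequence of infinite configurations whose gaps are $r(1+o(1))$ uniformly, with $r\to\infty$. Suppose that $\omega\ge0$, $\|w\|_\infty=1$ and $r\|(\mathcal L_\xi+i\omega)w\|_\infty\to0$. Then, after passing to a subsequence and shifting indices, there are $\sigma\in\mathbb R$ and a nonzero bounded solution of*
$$a_{j+1}=\mathsf D(\theta_j+\sigma e^{i\gamma})\,\mathsf Ma_j,\qquad\theta_j=\lim k(p_{j+1}-p_j)\bmod2\pi.\tag{6.1}$$

*Proof.* Since $e^{i\beta}\partial_x^2$ is sectorial, $\omega$ is bounded. Let $\omega\to\omega_\infty$. Near each pulse, $w$ converges in $C^1_{\rm loc}$ to a bounded solution of the one-pulse equation. Pairing with $\Psi^a$ gives $(i\omega_\infty-1)\langle\Psi^a,w\rangle=0$. So the limit solves (4.2) and is orthogonal to $\Psi^1,\Psi^2$. By (R1) it vanishes unless $\omega_\infty=\omega_*$.

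On the part of a gap at distance at least $h$ from the pulses, the functions $w_i\pm w_i'/\kappa_i$ satisfy $f'=\pm\kappa_if$ up to a term with integral $O(e^{-h})+o(1)$. Integrate each in the direction in which it does not grow. This bounds $w$ on the gap by its values near the pulses. Hence some local limit is nonzero, and $\omega_\infty=\omega_*$.

Write $\kappa_1=i\hat k$, where $\hat k=k+(\omega-\omega_*)e^{i\gamma}/(2k)+O(|\omega-\omega_*|^2)$. Let $\sigma=\lim(\omega-\omega_*)r/(2k)$. If $\sigma=+\infty$, the same integration shows that each local limit has $a_+=0$ on the left and $a_-=0$ on the right. It then vanishes, because $t_2\ne0$. The case $\sigma=-\infty$ is excluded in the same way by $t_1\ne0$.

So $\sigma$ is finite. The phase of a pulse does not affect $\mathsf M$, and integration across the gaps gives (6.1). ∎

### Step 2. Doubling a pulse

Call data *attainable* if they are a limit of data of regular pulses of the given equation.

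**Lemma 6.2.** *Let $(\nu,k,\rho,\mathsf M)$ be attainable, with $\rho_1\ne0$ and $k/\nu$ irrational. Then, for every $\theta\in\mathbb R$, the data $(\nu,k,\mathcal T\rho,\mathsf M_\theta)$ are attainable, where $\mathsf M_\theta=\mathsf D(-\theta/2)\mathsf M\mathsf D(\theta)\mathsf M\mathsf D(-\theta/2)$. The entries of $\mathsf M_\theta$ are*
$$t_1'=t_1^2-m^2e^{-2i\theta},\qquad t_2'=t_2^2-m^2e^{2i\theta},\qquad m'=m(t_1e^{i\theta}+t_2e^{-i\theta}).\tag{6.2}$$

*Proof.* Let $U$ be regular with $\rho_1\ne0$. Take two copies at a distance close to $r$, where $r\to\infty$ in the progression of (4.3) and $kr\to\theta$ modulo $2\pi$.

*Existence.* Zero is not in the essential spectrum, so $\mathcal L_\xi$ is uniformly invertible. For $\Omega=O(\varepsilon)$, the contraction principle gives $A=U_\xi+w$ with $w=O(\varepsilon)$ and
$$\mathcal F(A)-i\Omega A=\sum b_j^aZ_j^a,\qquad b_j^a=\langle\Psi_j^a,w\rangle .$$
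By (4.3), $b_j=\varepsilon F_j(\xi)-(0,\Omega)+o(\varepsilon)$ in $C^1$. For even configurations, we solve $b=0$ for $(R,\Omega)$ near the corner $(0,0)$ of (4.4). This gives a pulse, whose $(\nu,k)$ converge to those of $U$.

*Small eigenvalues.* Its linearization $\mathcal L$ has exactly four eigenvalues in a fixed small disc about zero. Differentiating the last identity gives
$$\mathcal L\,\partial_\xi A=\sum(\partial_\xi b_j^a)Z_j^a,\qquad\partial_\xi A=Z+o(1).$$
Applying the spectral projection shows that $\mathcal L$ acts on the corresponding subspace as $\varepsilon(DF+o(1))$. The eigenvalues of $DF$ are $0,0,-2\nu,2\rho_1$, and symmetry provides two exact zeros.

The adjoint kernel therefore converges to the combinations of the $\Psi_j^a$ given by (4.5). Its tail coefficients converge too, since the potentials converge on the half-line to the right of the right pulse, with uniform exponential decay. So the new $\rho$ tends to $\mathcal T\rho$.

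*Other imaginary eigenvalues.* Apply the proof of Lemma 6.1 to the two pulses. On the outer half-lines, the components that would grow must vanish. So an imaginary eigenvalue outside the disc yields, in the limit,
$$t_2^2=m^2e^{2i(\theta+\sigma e^{i\gamma})}\quad\text{or}\quad t_1^2=m^2e^{-2i(\theta+\sigma e^{i\gamma})}$$
for some real $\sigma$. The moduli determine $\sigma$, so this happens for at most four values of $\theta$ modulo $2\pi$.

At the new neutral frequency, the bounded solutions form a space of dimension at least two. The same limit argument shows that they are determined by their left amplitudes, and that the transfer matrix tends to $\mathsf M_\theta$. So, apart from those four values of $\theta$, the new pulses are regular for large $r$.

Finally, let the data of $U$ tend to the given data. Since $k/\nu$ is irrational, the available limits $\theta$ become dense. ∎

### Step 3. Choice of the pulse, and the spectral gap

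We apply Lemma 6.2 $n-1$ times, starting from $U_0$. By (6.2), the mean of $|t_1'|^2-|t_2'|^2$ over $\theta$ is $|t_1|^4-|t_2|^4$. So we can keep $|t_1|\ne|t_2|$, and then $m\ne0$ persists as well.

At the last doubling, $m'$ runs over an ellipse around the origin, and we choose it purely imaginary. The resulting attainable matrix has the form
$$\mathsf M_*=\mathsf D(z_0/2)\,\mathsf N(\eta_0)\,\mathsf D(z_0/2),\qquad\mathsf N(\eta_0)=\begin{pmatrix}\cosh\eta_0&i\sinh\eta_0\\-i\sinh\eta_0&\cosh\eta_0\end{pmatrix},\quad\eta_0\in\mathbb R\setminus\{0\}.$$
Write $z_0=\chi_0-\sigma_0e^{i\gamma}$ with $\chi_0,\sigma_0$ real.

For real $\chi_1$ there is a real $\chi_2$ such that
$$\mathsf N(\eta_0)\mathsf D(\chi_1)\mathsf N(\eta_0)=\mathsf D(\chi_2/2)\mathsf N(\eta_1)\mathsf D(\chi_2/2),\qquad\sinh\eta_1=\sinh2\eta_0\cos\chi_1 .$$
Fix $\chi_1$ near $\pi/2$, so that $\eta_1$ is nonzero and small. Two pulses with this phase between them form an almost transparent *block*.

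Call a sequence $(\theta_j)$ *$N$-admissible* if, modulo $\pi$ and up to errors of at most $1/N$,
$$\theta_{2j}\equiv\theta^{\rm in}:=\chi_1-\chi_0,\qquad\theta_{2j+1}\equiv\theta^{\rm out}+\varphi_{j+1}-\varphi_j,\qquad\theta^{\rm out}:=-\chi_0-\chi_2 .$$
Here the $\varphi_j$ are real, and at most four of any $N$ consecutive ones are nonzero. They represent displacements of a few blocks.

**Lemma 6.3.** *There is $N$ such that (6.1) has no nonzero bounded solution for any $\sigma\in\mathbb R$, any $N$-admissible sequence, and any $\mathsf M$ within $1/N$ of $\mathsf M_*$.*

*Proof.* Otherwise, let $N\to\infty$ and normalize and shift the solutions. Since $t_1t_2\ne0$, $\sigma$ stays bounded. In the limit we obtain a nonzero bounded solution of
$$a_{j+1}=\mathsf D\big(\theta_j+\chi_0+(\sigma-\sigma_0)e^{i\gamma}\big)\mathsf N(\eta_0)a_j ,$$
with exact phases and at most four nonzero $\varphi_j$.

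The matrix $\mathsf N(\eta_0)$ preserves the form $|a_+|^2-|a_-|^2$. If $\sigma\ne\sigma_0$, each step changes this form, always in the same direction, by at least $c|a_j|^2$. Then $\sum|a_j|^2<\infty$, so the form tends to zero at both ends, and $a=0$.

If $\sigma=\sigma_0$, the recursion over blocks becomes
$$b_{j+1}=\pm\mathsf D(-\varphi_j)\mathsf N(\eta_1)\mathsf D(\varphi_j)b_j .$$
This is $b_{j+1}=\pm\mathsf N(\eta_1)b_j$, apart from at most four terms of size $O(\eta_1)|b_j|$. The matrix $\mathsf N(\eta_1)$ is Hermitian and hyperbolic, so its Green function is bounded by one. Hence $\sup|b_j|\le C|\eta_1|\sup|b_j|$, and $b=0$. ∎

We now choose two more integers. Choose $n_1$ large, as in Proposition 4.6, with $2n_1\pi k/\nu$ within $1/(20N)$ of $\pi\mathbb Z$. Choose $J$ so that the numbers $jk\pi/\operatorname{Re}\mathcal T^n\rho$, $1\le j\le J$, are $1/(20N)$-dense modulo $\pi$.

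These conditions, the inequalities $\mathcal M\neq0$, and the $1/(20N)$-density of $(2\pi k/\nu)\mathbb Z$ modulo $\pi$ persist under small changes of the data, with $20N$ replaced by $10N$. Fix a regular pulse $U$ whose data are so close to $(\nu,k,\mathcal T^{n-1}\rho,\mathsf M_*)$ that they all hold and Lemma 6.3 applies. From now on, $\nu,k,\rho$ denote the data of $U$.

Call a configuration *admissible* if it is even and $2l$-periodic, its gaps lie in $[r-1,r+4\sqrt r]$, and the phases $k(p_{j+1}-p_j)$ are $N$-admissible. For large $r$, Lemmas 6.1 and 6.3 and the Fredholm alternative give
$$\|(\mathcal L_\xi+i\omega)^{-1}\|\le r^2\qquad(\omega\in\mathbb R)\tag{6.3}$$
on even $2l$-periodic continuous functions, for all admissible $\xi$ and all $l$.

### Step 4. Reduction to the motion of blocks

Take $A-\mathcal R[A]$ as the new unknown in (2.4), and pass to the coordinates of (4.1). The equation becomes $A_t=\mathcal F(A)+\mathcal R[A]$, with a new map $\mathcal R$ that is $C\eta$-small. We choose $\eta$ last, so that $C\eta\le\varepsilon^2$. In this step, weights have logarithmic derivative at most $\varepsilon$.

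Let $\xi(t)$ be a path of admissible configurations with $|\dot\xi|\le r\varepsilon$. By (6.3) and sectoriality, each frozen operator $\mathcal L_\xi$ has a Green function in time with $\|G_\xi(t)\|\le Cr^2e^{-|t|/(2r^2)}$.

The kernels $G_{\xi(t')}(t-t')$ and $G_{\xi(t)}(t-t')$ give right and left inverses of $\partial_t-\mathcal L_{\xi(t)}$, up to errors $O(r^7\varepsilon)$. So this operator is invertible on bounded functions, with norm at most $Cr^4$ in every weighted norm.

Since $\mathcal F(U_\xi)=O(\varepsilon)$, the contraction principle gives a unique small solution of
$$w_t=\mathcal F(U_\xi+w)+\mathcal R[U_\xi+w]-\sum Z_j^a\langle\Psi_j^a,w\rangle .$$
Both $w$ and its weighted Lipschitz constant with respect to $\xi$ are $O(r^C\varepsilon)$. The function $A=U_\xi+w$ solves our equation at all times when $\dot\xi_j=b_j:=\langle\Psi_j,w\rangle$.

Pairing the equation for $w$ with $\Psi_j$ and using (4.3), we get $\dot b_j+b_j=\varepsilon F_j(\xi)+O(r^C\varepsilon^2)$. As $\xi$ varies slowly, $b_j=\varepsilon F_j(\xi)+O(r^C\varepsilon^2)$. In the time $\varepsilon t$, it remains to solve
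$$\xi'=F(\xi)+\mathcal E[\xi].\tag{6.4}$$
Here $\mathcal E$, and its Lipschitz constant with respect to $\|\xi\|_\varpi+\|\xi'\|_\varpi$, are at most $\varepsilon^{1/2}$.

Now take $r$ in the progression of (4.3), with $kr$ within $1/(10N)$ of $\theta^{\rm in}$ modulo $\pi$. Group the pulses into blocks with $y=(R,\psi)$ near $(0,0)$, separated by gaps of at least $r+\sqrt r-O(1)$. The tails between blocks then have size at most $C\delta_1$, where $\delta_1=e^{-\sqrt r}$.

Let $\hat\xi$ denote the coordinates (4.5) of the blocks, with their common rotation removed. The internal variables satisfy
$$y'=\operatorname{diag}(-2\nu,2\rho_1)y+O(|y|^2+\delta_1).$$
The linear part is hyperbolic. So for a given path $\hat\xi$ there is a unique bounded solution $y=O(\delta_1)$, and its weighted Lipschitz constant is $O(\delta_1)$.

Substitute it in the equations for $\hat\xi$ and rescale time by a constant times $\delta_1$. By the computation leading to (4.6), the blocks satisfy (6.4) again, with $\rho$ replaced by $\mathcal T\rho$. The gaps are now measured from a base value $r+\sqrt r+O(1)$. We choose this value in its progression so that its phase is within $1/(10N)$ of $\theta^{\rm out}$. The new $\mathcal E$ and its Lipschitz constant tend to zero as $r\to\infty$.

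### Step 5. Steering the blocks

We write $\xi$, $\rho$ and $t$ for the block coordinates, the block coefficient and the slow time. Thus $\rho_1>0$.

*Layout.* Let $\delta$ be small. Divide $(0,l)$ into at least $N$ equal cells, each containing two pairs of blocks. The left pair has its home at level $0$ and the right pair at level $n_1$. Choose reference positions with these properties:

- the gap between the two pairs exceeds the base value by $\log(1/\delta)+O(1)$;
- the gap between neighbouring cells is $r+3\sqrt r+O(1)$;
- both kinds of gap have phase within $1/(10N)$ of $\theta^{\rm out}$.

The ends $0$ and $l$ lie at midpoints of gaps between cells, and the configuration is extended evenly. This is possible for every large $l$, because the cell length may vary in an interval.

With $y=(R,\psi)$ and $\zeta=(P,\Phi)$, each pair satisfies
$$y'=f(y)+g,\qquad\zeta'=h(y)+\tilde g,\tag{6.5}$$
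where $f,h$ are the right sides of (4.4). The terms $g,\tilde g$ consist of the tail of the other pair in the cell, which has size comparable to $\delta$, and a remainder. We take $r$ large after fixing $\delta$, so that the remainder and its Lipschitz constant are at most $\delta^3$.

*Schedule.* Cut time into slots $I_n=[nT,(n+1)T]$, with $T=\log^2\delta$. A *task* consists of $J+1$ loops made by one pair, one edge per slot, while the other pair of the cell rests at home. A *round* consists of $2N$ task periods. The pairs of cell $j$ act in periods $2j$ and $2j+1$ modulo $2N$.

The first loop of a task has zero displacement, and the direction of its first edge records a prescribed bit. The other loops move the pair towards its reference position by $j\pi/\rho_1$, with $1\le j\le J$. We choose $j$ from the position at the start of the task, so that the pair ends within $1/(10Nk)$ of its reference position modulo $\pi/k$.

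Suppose that the error in executing a round tends to zero with $\delta$. Then every pair stays within a fixed distance of its reference position. At most four of any $N$ consecutive blocks are moving at a time, so the path is admissible.

*The linear problem.* Given passage times $t_n$ within a fixed distance of the midpoints of the slots, let $\bar y$ follow the scheduled edges, centered at the $t_n$. Cut it off along the edges so that it equals the corners near the ends of the slots. Then $\bar y'-f(\bar y)=O(e^{-cT})$.

Let $\mathbf n_n,\mathbf t_n$ be the coordinate vectors normal and tangent to the edge in slot $n$. Let $\chi\geq0$ be a fixed bump function with $\int\chi=1$. Consider
$$z'=Df(\bar y)z+g-\sum_n\lambda_n\chi(t-t_n)\mathbf n_n,\qquad z(t_n)\cdot\mathbf t_n=c_n.\tag{6.6}$$
On the edges, $Df$ is lower triangular, and it is diagonal on radial edges. Each diagonal entry is exponentially close to a nonzero constant between passages. At a passage it changes from positive to negative if its coordinate is tangent, and from negative to positive if it is normal. These two cases alternate.

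We can therefore solve the two scalar equations in turn, between consecutive tangent passages. This gives a unique bounded solution $(z,\lambda)$, with exponentially decaying kernels that are uniform in $T$. Pairing with the adjoint solution $a$ of Section 4.3 gives
$$\lambda_n\int a\chi=\int_{I_n}a(t-t_n)\,g\cdot\mathbf n_n\,dt+O(e^{-cT})\sup_{I_n}|z|.\tag{6.7}$$

*A fixed point problem.* A *plan of length $M$* specifies the edges in the slots $0\le n<M$, and an integer $j_n$ for each edge. All pairs rest at other times. The unknown is $\mathbf x=(z,\mathfrak e,e)$, with components for all pairs and edges, subject to
$$|z|+|z'|\le C_1\delta,\qquad|\mathfrak e|\le C_2\delta,\qquad\mathfrak e=0\text{ outside }[0,MT],\qquad|e_n|\le\delta^{1/2}.\tag{6.8}$$

It determines a path $\xi$ recursively. Put $y=\bar y+z$ and $\zeta'=h(\bar y)+\mathfrak e$, with $\zeta(0)$ at its reference value. Given the path up to time $nT$, define $t_n$ by
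$$\arg(\mathcal Mu_*)=\frac\pi2+2\pi j_n+e_n,\qquad u_*=u(nT)\,e^{i(\tilde W-W_-)(t_n-nT)}.\tag{6.9}$$
The argument is understood as a real affine function of $\xi(nT)$ and $t_n$. This equation determines $t_n$, because $\tilde W\ne W_-$. For a right pair we use the mirror image. After rescaling time, both cases are covered by Proposition 4.6.

We define $\hat{\mathbf x}=\mathcal S\mathbf x$ as follows. Let $(\hat z,\lambda)$ solve (6.6) with $c_n=0$ and with the forcing
$$f(\bar y+z)-Df(\bar y)z-\bar y'+g[\xi].$$
Then set
$$\hat{\mathfrak e}=1_{[0,MT]}\big(h(\bar y+z)-h(\bar y)+\tilde g[\xi]\big),\qquad\hat e_n=e_n+\frac{\lambda_n\int a\chi}{|\mathcal Mu_*|}.$$
At a fixed point all $\lambda_n$ vanish, so (6.5) holds on $[0,MT]$.

Within a slot, the actual tail differs from the ideal tail of Section 4.3 by a relative error $O(\sup|z|+T\sup|\mathfrak e|+e^{-cT})$. By (6.7) and (6.9),
$$\hat e_n=e_n-\sin e_n+O(\delta T).$$
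Hence $\mathcal S$ preserves (6.8), for suitable $C_1,C_2$ and small $\delta$, as long as the path is admissible and the $t_n$ stay near the midpoints.

*Contraction.* Let $\Delta$ denote the difference of two such data, and let $D_n=\sup_{t\le nT}|\Delta\zeta|$. Then
$$|\Delta t_n|\le C(D_n+|\Delta z(nT)|+|\Delta e_n|),\qquad D_{n+1}\le D_n+C|\Delta t_n|+T\sup_{I_n}|\Delta\mathfrak e|.$$
Fix a large constant $K$, independent of $\delta$. Let $\|\cdot\|_*$ be the supremum norm with weight $K^{-\max(t,0)/T}$, and put
$$\|\mathbf x\|=\delta^{-1/2}(\|z\|_*+\|z'\|_*)+\delta^{-1/4}\|\mathfrak e\|_*+\|e\|_* .$$
The recursion gives
$$\|\Delta\xi\|_*+\|\Delta\xi'\|_*+\|\Delta t\|_*\le C\|\Delta\mathbf x\|.\tag{6.10}$$

The difference $\Delta\hat z$ solves (6.6) with weighted data $O(\delta)\|\Delta\mathbf x\|$. This includes the terms caused by shifting the $t_n$, since they multiply quantities of size $O(\delta)$. Next,
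$$\|\Delta\hat{\mathfrak e}\|_*\le C\|\Delta z\|_*+C\delta\|\Delta\mathbf x\|.$$
Finally, (6.7) and the form of the relative error give
$$\|\Delta\hat e\|_*\le C(\|\Delta z\|_*+T\|\Delta\mathfrak e\|_*+\delta T\|\Delta\mathbf x\|).$$
So $\mathcal S$ has Lipschitz constant at most $CT\delta^{1/4}<1/2$.

*Choosing the plan.* We construct plans and fixed points $\mathbf x^M$, with paths $\xi^M$, by induction. For $M=0$ the contraction principle applies directly.

Given $\mathbf x^M$, extend the plan by one slot. Choose the edges according to the schedule, using the positions $\xi^M(MT)$ for tasks that start now. Choose the integers $j_M$ so that (6.9), with $e_M=0$, puts $t_M$ within a fixed distance of the midpoint. Let $\mathcal S_{M+1}$ be the new map. We claim that
$$\|\mathcal S_{M+1}\mathbf x^M-\mathbf x^M\|\le C\delta^{1/2}K^{-M}.\tag{6.11}$$

The old and new paths built from $\mathbf x^M$ agree up to time $MT$, and differ by at most $C(1+t-MT)$ afterwards. So the remainders in (6.5) differ by $O(\delta^3TK^{-M})$ in $\|\cdot\|_*$. All other changes in the linear problem are $O(\delta)$ and are supported in $t\ge MT$. This gives (6.11) for the components $z$ and $\mathfrak e$. For $e_n$ with $n<M$ it follows from (6.7), and for $e_M$ from $\hat e_M=O(\delta T)$.

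Consider the set of $\mathbf x$ that satisfy (6.8) and $\|\mathbf x-\mathbf x^M\|\le\delta^{1/3}K^{-M}$. By induction, they satisfy $\|\mathbf x-\mathbf x^n\|\le2\delta^{1/3}K^{-n}$ for every $n\le M$. The construction of the path is causal, so (6.10) gives
$$|\xi(nT)-\xi^n(nT)|\le C\delta^{1/3}.$$
Thus every choice in the plan was made from values that remain correct to within $C\delta^{1/3}$. The further error in a round is $O(\delta T)$. So the path is admissible, and the passage times stay near the midpoints.

By (6.11), $\mathcal S_{M+1}$ is a contraction of this set into itself. Its fixed point is $\mathbf x^{M+1}$, which completes the induction.

### Step 6. Completion of the proof

The construction can start at the beginning of any round. Prescribe one bit for each cell and each round in $\mathbb Z$. For every finite range of rounds, we obtain a function $A$ that solves the equation during those rounds and realizes those bits.

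These functions are uniformly bounded and equicontinuous. The map $\mathcal R$ is continuous under bounded locally uniform convergence, as the weight $e^{-|t|/2}$ shows. So a subsequence converges to an entire solution $A^\varsigma$.

Suppose that two patterns differ in the bit of a left pair. During the first slot of that task, the pair moves by approximately $\pi/(2\rho_1)$ in one solution and $-\pi/(2\rho_1)$ in the other. At the start or the end of the slot, its two positions therefore differ by at least $\pi/(4\rho_1)$, and by at most a fixed constant.

All other pulses are far away, and $|U|$ differs from each of its nontrivial translates. Hence the solutions differ by a fixed $e_0>0$ at that time, and this persists in the limit. The number of cells is proportional to $l$, so $(c_1,c_2)\in\mathcal U$.

The entropy bounds follow by taking $\mathcal R=0$ and counting patterns. ∎

## 7. Proof of Theorem 3.2

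Write the critical root as $\varepsilon^2+i\omega$, so that now $\varepsilon=\mu^{1/2}$. Take $\phi_0,\psi_0,d$ at this root. By scaling $x$ and $\phi_0$, we may assume $\operatorname{Re}d=\operatorname{Re}g=1$.

The operator $\mathcal H$ and the weights now refer to the slow variables $(\varepsilon x,\varepsilon^2t)$. We use $d$ in $\mathcal H$, which changes it by $o(1)$ in norm. Every estimate below holds both for the supremum norm and for the weighted Lipschitz constants.

Let $\mathcal D_\varepsilon$ have symbol $\triangle(\lambda+2\varepsilon^2,k)$, and let $\mathcal D$ have symbol $\triangle(\lambda,k)$. Then (2.1) reads
$$\mathcal D_\varepsilon u=\mathcal K(u):=(\mathcal D_\varepsilon-\mathcal D)u+G(u^t).$$
Let $\mathsf S$ be convolution with $\sigma^3\chi(\sigma x,\sigma^2t)$, where $\sigma=\varepsilon^{1/20}$. Here $\chi$ is smooth, compactly supported and even in $x$, with integral one.

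**Step 1. Splitting the inverse.** We claim that
$$\mathcal D_\varepsilon^{-1}=\varepsilon^{-2}\big(\phi_0(0)e^{i\omega t}\,\mathsf S\mathcal H\mathsf S\,e^{-i\omega t}\psi_0+\text{c.c.}\big)+\mathcal G,\qquad\|\mathcal G\|\le\varepsilon^{-1/8}.\tag{7.1}$$
It suffices to bound the $L^1$ norm of the kernel of $\mathcal G$ when $\lambda$ runs over the lines $\operatorname{Re}\lambda=\pm\varepsilon^2/2$.

Away from $(\pm i\omega,0)$, this norm is $O(1)$. This follows from (H2) and Wiener's lemma, since $\mathcal D_\varepsilon$ is a heat operator plus convolution with a measure.

Near $(i\omega,0)$, put $\varrho_1=|\operatorname{Im}\lambda-\omega|+k^2+\varepsilon^2$. The critical factor of the symbol has modulus comparable to $\varrho_1$, and the symbol of $1-\mathsf S^2$ is $O(\varrho_1/\sigma^2)$. So the symbol of $\mathcal G$ is $O(\sigma^{-2})$, with the corresponding derivative bounds on each shell $\varrho_1\sim2^{-j}$. There are $O(|\log\varepsilon|)$ shells, and (7.1) follows.

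**Step 2. Averaging.** Suppose that $|\partial_x^a\partial_t^bf|\le C_{ab}\sigma^{a+2b}$ for all $a,b$. Integration by parts gives $\mathsf S(e^{ij\omega t}f)=O(\varepsilon^4)$ for $j\ne0$.

For $j=0,\pm2$, a finite Taylor expansion of the symbol inverts $\mathcal D_\varepsilon$ on $e^{ij\omega t}f$, with residual $O(\varepsilon^4)$. Therefore
$$\mathcal G(e^{ij\omega t}f)=e^{ij\omega t}\triangle(ij\omega,0)^{-1}f+o(1).\tag{7.2}$$

**Step 3. The amplitude.** Put
$$u=\varepsilon u_1+v,\qquad u_1=Be^{i\omega t}\phi_0(0)+\text{c.c.},\qquad B=\mathsf S\tilde A .$$
By (7.1), $u$ solves (2.1) provided that
$$v=\mathcal G\mathcal K(u),\qquad\tilde A=\varepsilon^{-3}\mathcal H\mathsf S\big(e^{-i\omega t}\psi_0\mathcal K(u)\big).$$

For bounded $\tilde A$, the first equation is a contraction. It gives $v=\frac12\varepsilon^2\mathcal GF_2(u_1^t,u_1^t)+O(\varepsilon^{11/4})$. The function $B$ satisfies the bounds of Step 2, so (7.2) yields
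$$v^t=\varepsilon^2\big(|B|^2h_{11}+(B^2e^{2i\omega t}h_{20}+\text{c.c.})\big)+o(\varepsilon^2).$$
Substitute this in the second equation. The operator $\mathsf S$ removes the nonresonant harmonics, and (2.2) gives
$$\tilde A=\mathcal H\mathsf S\mathcal N(B)+\mathcal R_0[\tilde A],$$
where $\mathcal R_0$ is $o(1)$-small.

Solve this for $\tilde A=\tilde A[B]$ by contraction. The remaining condition $B=\mathsf S\tilde A[B]$ is (2.4), with
$$\mathcal R[B]=(\mathsf S^2-1)\mathcal H\mathcal N(B)+\mathsf S\mathcal R_0[\tilde A[B]].$$
In the slow variables $\mathsf S$ is an approximate identity, so $\|(\mathsf S^2-1)\mathcal H\|\to0$. Thus $\mathcal R$ is $\eta$-small for small $\alpha$.

Definition 2.1, applied on the interval of length $\varepsilon l$, now gives entire Neumann solutions $u^\varsigma=O(\varepsilon)$. They are indexed by sequences in at least $e^{\kappa\varepsilon l}$ letters, with one letter per time $T_0/\varepsilon^2$.

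Since $B$ is almost constant over one period $2\pi/\omega$, different letters separate the solutions by at least $c\varepsilon$. The closure of their orbits is compact and invariant, and its entropy is at least $\kappa\varepsilon^3l/T_0$. ∎

## 8. Conclusion

The two coefficients $d$ and $g$ of the Hopf normal form suffice to guarantee extensive spatiotemporal chaos, unless their arguments fall in a closed null set. Neither a Benjamin–Feir instability nor a delay is needed. The result applies to almost all of the supercritical Hopf boundary that ends at a Turing-Hopf point, on the side where the Turing modes are damped.

The theorem has limits. The exceptional set is not explicit, and we do not know whether it is larger than the diagonal $c_1=c_2$. The constants are very small. The solutions constructed are unstable, so the chaos is topological, and nothing is claimed about typical initial data. Subcritical bifurcations, and the side of a Turing-Hopf point where the Turing modes are active, are not treated.
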